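\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Abs}[1]{{\left|{#1}\right|}}
\newcommand{\Norm}[1]{{\left\|{#1}\right\|}}
\newcommand{\Set}[1]{{\left\{{#1}\right\}}}
\newcommand{\inner}[2]{{\langle #1, #2 \rangle}}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\Qed}{\hfill$\Box$\medskip}

\newcounter{dfn}
\newenvironment{dfn}{\sffamily\vskip 0.10in\refstepcounter{dfn}%
  \noindent{\bfseries Definition \thedfn\ }}{\vskip 0.10in}
\newcounter{othm}
\renewcommand{\theothm}{\Alph{othm}}
\newenvironment{othm}{\sffamily\vskip 0.10in\refstepcounter{othm}%
  \noindent{\bfseries Theorem \theothm\ }}{\vskip 0.10in}
\newcounter{mysec}
\newcommand{\mysection}[1]{\vskip 0.25in\refstepcounter{mysec}%
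  \noindent{\large\bfseries \S\themysec.\ #1}\par\nopagebreak\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}

\begin{document}

\title{On a problem of Fuglede about tiles of the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fuglede conjectured that a set which tiles $\RR^d$ by translation has an
orthogonal basis of exponentials. Counterexamples are known for every
$d\ge2$. We prove that the statement is true for $d=1$: every bounded
measurable tile of the real line is spectral.
We obtain this by proving the Coven--Meyerowitz conjecture, which
characterizes the finite sets that tile the integers by the cyclotomic
factors of their generating polynomials. Both results follow from the fact
that, in a tiling of a finite cyclic group, either factor may be replaced by
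a set defined by restricting digits.

We also prove Haj\'os's quasiperiodicity conjecture for cyclic groups.
\end{abstract}

\mysection{A problem of Fuglede}

\noindent
The question studied here is one half of a conjecture made in
\cite{fuglede}.
\begin{quotation}
({\bf Fuglede}) Suppose that the translates of a bounded measurable set
$\Omega\subseteq\RR^d$ tile space. Must $L^2(\Omega)$ have an orthogonal
basis which consists of exponentials?
\end{quotation}
We write $e_\lambda(x)=\exp 2\pi i\inner{\lambda}{x}$.

\begin{dfn} (Tiles and spectral sets)\\
Let $\Omega\subseteq\RR^d$ have finite positive measure. We say that $\Omega$
{\em tiles} with the set $T$ if $\sum_{t\in T}\one_\Omega(x-t)=1$ for almost
all $x$. We call $\Omega$ {\em spectral}, and $\Lambda$ a {\em spectrum} of
$\Omega$, if the functions $e_\lambda$, $\lambda\in\Lambda$, are an orthogonal
basis of $L^2(\Omega)$.
\end{dfn}

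For lattice tilings the answer is positive. As usual $L^*$ denotes the
lattice dual to $L$.

\begin{othm}\label{th:lattice}
({\bfseries Fuglede \cite{fuglede}})
A set tiles with the lattice $L$ if and only if it has $L^*$ as a spectrum.
\end{othm}

By the theorem of Venkov and McMullen, any tiling by a convex body can be
replaced by a lattice tiling, so convex tiles are spectral. This is the route
by which Kolountzakis and R\'ev\'esz \cite{turan} solved Tur\'an's extremal
problem for convex tiles, as a special case of their theorem on spectral
domains. Lev and Matolcsi \cite{convex} later proved that spectral convex
bodies tile.

Without convexity the picture changes. After Tao \cite{tao} had found a
spectral set which does not tile, tiles with no spectrum were constructed in
dimension $5$ by Kolountzakis and Matolcsi \cite{nospectra}, in dimension $4$
by Farkas and R\'ev\'esz \cite{dim4}, in dimension $3$ by Farkas, Matolcsi and
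M\'ora \cite{dim3}, and recently in dimension $2$ by Zhang \cite{zhang}.
This leaves the line, where the answer was known to be positive for special
classes, such as unions of two or three intervals \cite{two,three}.

We show that on the line the answer is always positive
(Corollary \ref{cor:line}). A tile of $\RR$ need not have a lattice tiling, as
the set $(0,1)\cup(2,3)$ shows. What is needed, then, is a substitute for the
Venkov--McMullen theorem: a way to replace an arbitrary tiling by one from
which a spectrum can be read off.

\medskip\noindent
{\em Remark.} We do not address the other half of Fuglede's conjecture, that
spectral sets tile. See \cite{squarefree} for recent work on it in cyclic
groups.

\mysection{A problem of Coven and Meyerowitz}

\noindent
It is known \cite{lagarias-wang,universal,dutkay-lai} that the problem on the
line reduces to one about tilings of the integers, and these have a long
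history of their own.

\begin{dfn} (Complements)\\
For subsets $A,B$ of an abelian group $G$ we write $A\oplus B=G$ if each
element of $G$ has exactly one representation $a+b$ with $a\in A$, $b\in B$.
We then call $A$ a {\em complement} of $B$. A {\em tile} of $G$ is a set which
has a complement.
\end{dfn}

To a finite nonempty set $A$ of nonnegative integers we attach the polynomial
$A(X)=\sum_{a\in A}X^a$. Let $\Phi_m$ be the $m$-th cyclotomic polynomial, and
let $S_A$ be the set of prime powers $s>1$ for which $\Phi_s$ divides $A(X)$.
Coven and Meyerowitz \cite{cm} introduced two conditions.
\begin{itemize}
\item[(T1)] $\Abs{A}=\prod_{s\in S_A}\Phi_s(1)$.
\item[(T2)] If $s_1,\dots,s_k\in S_A$, $k\ge1$, are powers of distinct primes,
then $\Phi_{s_1\cdots s_k}$ divides $A(X)$.
\end{itemize}

\noindent
{\bf Example:} The set $\Set{0,1,2,3,4,5}$ has polynomial $\Phi_2\Phi_3\Phi_6$
and satisfies both conditions. The set $\Set{0,1,2,4,5,6}$ has polynomial
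$\Phi_3\Phi_8$ and satisfies only (T1).

\begin{othm}\label{th:cm}
({\bfseries Coven and Meyerowitz \cite{cm}})
If $A$ satisfies (T1) and (T2) then it is a tile of $\ZZ$. Every finite tile
of $\ZZ$ satisfies (T1), and it satisfies (T2) if its cardinality has at most
two distinct prime factors.
\end{othm}

Whether the restriction on the cardinality can be removed is the content of
the following conjecture (see also \cite{konyagin-laba}).

\begin{conjecture}\label{conj:cm}
{\rm ({\bf Coven and Meyerowitz})}
Every finite tile of $\ZZ$ satisfies {\rm (T2)}.
\end{conjecture}

\L aba \cite{laba} showed that (T1) and (T2) together produce a spectrum.
Conjecture \ref{conj:cm} was known for tilings of square-free period, by an
argument of \L aba and Meyerowitz (see \cite{shi}). The strongest results that
we know of are those of \L aba and Londner
\cite{ll-methods,ll-odd,ll-even,ll-splitting}, who proved it for the periods
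$(pqr)^2$, with $p,q,r$ prime, and for certain periods whose prime factors
differ greatly in size.

The tilings constructed in the proof of Theorem \ref{th:cm} use sets of the
following kind.

\begin{dfn}\label{dfn:standard} (Standard sets)\\
Let $G$ be cyclic of order $\prod_p p^{n_p}$, and fix a generator $g_p$ of
each Sylow subgroup. The {\em digits} of $G$ are the sets
$$
I_{p,k}=\Set{x\,p^kg_p:\ 0\le x<p},\ \ \ (0\le k<n_p).
$$
Each element of $G$ is, in exactly one way, a sum of one element from every
digit. A {\em standard set} is the sum of some of the digits, the empty sum
being $\Set{0}$.
\end{dfn}

It is known that a tile of a cyclic group satisfies (T2) precisely when it has
a standard complement; see \cite{ll-methods}.

\mysection{Connecting the two problems}

\noindent
The following theorem gives the replacement we are looking for.

\begin{theorem}\label{th:main}
For every tile $B$ of a finite cyclic group $G$ there is a standard set $V$
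such that every complement of $B$ is also a complement of $V$.

More generally, let $G$ be the direct sum of a finite cyclic group $G_1$ and a
finite abelian group $G_0$, of coprime orders. For every tile $B$ of $G$ there
are a standard set $V\subseteq G_1$ and a set $D\subseteq G_0$ such that every
complement of $B$ is a complement of $V+D$.
\end{theorem}

\begin{corollary}\label{cor:cm}
Conjecture \ref{conj:cm} is true. Thus a finite nonempty set of nonnegative
integers is a tile of $\ZZ$ if and only if it satisfies {\rm (T1)} and
{\rm (T2)}.
\end{corollary}

\begin{corollary}\label{cor:cyclic}
Let $L\subseteq M$ be lattices in $\RR^d$ with $M/L$ cyclic, and let
$T\subseteq M$ satisfy $T+L=T$. Then all the sets which tile with $T$ are
spectral, and they have a common spectrum.
\end{corollary}

\begin{corollary}\label{cor:line}
Every bounded measurable set $\Omega\subseteq\RR$ of positive measure which
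tiles by translation is spectral. If $\Omega$ tiles with $T$, the spectrum can
be chosen to depend on $T$ alone.
\end{corollary}

The case $T=M=L$ of Corollary \ref{cor:cyclic} is the situation of Theorem
\ref{th:lattice}. The last assertion of Corollary \ref{cor:line} gives the
one-dimensional case of the universal spectrum conjecture of Lagarias and Wang
\cite{universal}.

We derive the corollaries first. These derivations follow known lines
\cite{cm,laba,universal,dutkay-lai}, and we include them so that the argument
is complete. The new step is Lemma \ref{lm:split} below.

In a finite abelian group we identify a set with its indicator function, so
that $A\oplus B=G$ reads $A*B=1$. We write $\delta_x$ for the unit mass at $x$,
and $\ft{F}(\chi)=\sum_xF(x)\chi(x)$ for a character $\chi$. If $A\oplus B=G$
then
\begin{equation}\label{zeros}
\ft{A}(\chi)\ft{B}(\chi)=0\ \ \ \mbox{for all $\chi\neq1$}.
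\end{equation}

\begin{lemma}\label{lm:standard}
Let $V$ be a standard set in the cyclic group $G$, and let $S$ consist of the
numbers $p^{k+1}$ for which the digit $I_{p,k}$ is not used in $V$. There is a
set $\Lambda_0$ of characters of $G$ such that every complement $A$ of $V$ has
the following properties.
\begin{itemize}
\item[{\rm (a)}] $\Abs{A}=\prod_{s\in S}\Phi_s(1)$.
\item[{\rm (b)}] $\ft{A}(\chi)=0$ whenever the order of $\chi$ is a product of
one or more elements of $S$ which are powers of distinct primes.
\item[{\rm (c)}] The restrictions to $A$ of the characters in $\Lambda_0$ are
an orthogonal basis of $\ell^2(A)$.
\end{itemize}
\end{lemma}

\noindent{\em Proof.}
Part (a) holds because $\Abs{A}=\Abs{G}/\Abs{V}$ and $\Phi_{p^{k+1}}(1)=p$.

The geometric sum $\ft{I_{p,k}}(\chi)$ vanishes exactly when $\chi(g_p)$ has
order $p^{k+1}$, and the order of $\chi$ is the product of the orders of the
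numbers $\chi(g_p)$. Hence $\ft{V}(\chi)\ne0$ for the characters in (b), and
(b) follows from \eqref{zeros}.

Let $\Lambda_0$ consist of the characters given by
$$
\chi(g_p)=\exp\Bigl(2\pi i\sum_{k:\ p^{k+1}\in S}y_{p,k}\,p^{-k-1}\Bigr),
\ \ \ y_{p,k}\in\Set{0,\dots,p-1}.
$$
There are $\Abs{A}$ of them. The quotient of two of them has at $g_p$ either
the value $1$ or a value of order $p^{k+1}\in S$, where $k$ is the largest
index at which the two choices of $y_{p,k}$ differ. So distinct members of
$\Lambda_0$ are orthogonal on $A$, by (b), and this proves (c).
\Qed

\noindent{\em Proof of Corollary \ref{cor:cm}.}
Every tiling of $\ZZ$ by a finite set $A$ is periodic \cite{newman}. Thus, for
some $N$, the elements of $A$ are distinct modulo $N$ and form a complement of
a set $B\subseteq\ZZ/N\ZZ$. By Theorem \ref{th:main} they form a complement of
a standard set $V$. Let $S$ be as in Lemma \ref{lm:standard}.

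If $\chi$ has order $m$ then $\ft{A}(\chi)$ is the value of $A(X)$ at a
primitive $m$-th root of unity. So Lemma \ref{lm:standard}(b) says that
$\Phi_{s_1\cdots s_k}$ divides $A(X)$ whenever $s_1,\dots,s_k\in S$ are powers
of distinct primes. In particular $S\subseteq S_A$. On the other hand
$\prod_{s\in S_A}\Phi_s(1)$ divides $A(1)=\Abs{A}$, and each of its factors
exceeds $1$. By Lemma \ref{lm:standard}(a) we must have $S=S_A$, and (T1) and
(T2) follow. The converse is in Theorem \ref{th:cm}.
\Qed

\noindent{\em Remark.}
Conditions (T1) and (T2) can be tested in time polynomial in the diameter
$\Delta$ of $A$ \cite{algorithms}, so the same is now true of the property of
being a tile. Also, if $m>1$ is the least common multiple of $S_A$, then the set
$V$ above has period $m$, while $\varphi(m)\le\Delta$ by (T2). Hence every tile
has a tiling of period $O(\Delta\log\log\Delta)$ as $\Delta\to\infty$. Compare
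the bound $\exp(c(\log\Delta)^2/\log\log\Delta)$ of \L aba and Zakharov
\cite{period}.

\medskip
\noindent{\em Proof of Corollary \ref{cor:cyclic}.}
Put $G=M/L$ and $B=T/L$. Suppose that $\Omega$ tiles with $T$, let $Q$ be a
fundamental parallelepiped of $M$, and put
$$
A_x=\Set{m\in M:\ x+m\in\Omega},\ \ \ (x\in Q).
$$
For almost every $x$ we have $A_x\oplus T=M$. For these $x$ the set $A_x$
reduces injectively modulo $L$ to a complement of $B$. Its cardinality is
$k=\Abs{G}/\Abs{B}$, so $\Abs{\Omega}=k\Abs{Q}$.

The characters of $G$ are the $e_\lambda$ with $\lambda\in L^*$, taken modulo
$M^*$. By Theorem \ref{th:main} and Lemma \ref{lm:standard}(c) there is a set
$\Lambda_0\subseteq L^*$, depending only on $T$, $L$ and $M$, whose elements are
distinct modulo $M^*$ and give an orthogonal basis of $\ell^2(A_x)$ for almost
every $x$. For $f\in L^2(\Omega)$, $\lambda\in\Lambda_0$ and $\mu\in M^*$,
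$$
\int_\Omega f\,\overline{e_{\lambda+\mu}}
=\int_Q\overline{e_\mu(x)}\;\overline{e_\lambda(x)}
\sum_{m\in A_x}f(x+m)\overline{e_\lambda(m)}\,dx.
$$
Applying Parseval's identity first in $L^2(Q)$ and then in $\ell^2(A_x)$ we get
$$
\sum_{\lambda\in\Lambda_0}\sum_{\mu\in M^*}
\Abs{\int_\Omega f\,\overline{e_{\lambda+\mu}}}^2
=k\Abs{Q}\int_Q\sum_{m\in A_x}\Abs{f(x+m)}^2dx
=\Abs{\Omega}\,\Norm{f}_{L^2(\Omega)}^2.
$$
Taking for $f$ one of the $e_{\lambda+\mu}$ shows that these functions are
orthogonal, and the identity for general $f$ shows that they are complete.
Thus $\Lambda_0+M^*$ is a spectrum of $\Omega$.
\Qed

\noindent{\em Proof of Corollary \ref{cor:line}.}
We use the structure theorem for tilings of the line.

\begin{othm}\label{th:structure}
({\bfseries Leptin and M\"uller \cite{leptin}, Kolountzakis and Lagarias
\cite{line}})
Let $f\in L^1(\RR)$ be nonnegative, compactly supported and not zero. Suppose
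that the number of points of the nonempty set $T$ in an interval of length $1$
is bounded, and that $\sum_{t\in T}f(x-t)$ is constant almost everywhere. Then
$T$ is a finite union of arithmetic progressions $\alpha_j\ZZ+\beta_j$,
$\alpha_j>0$.
\end{othm}

Let $\Omega$ tile with $T$. Since $\Abs{\Omega\cap(\Omega+t)}>0$ for small $t$,
the distances between points of $T$ are bounded below, and Theorem
\ref{th:structure} applies. For the same reason the $\alpha_j$ are
commensurable, so $T$ is periodic. After a dilation we may assume that
$T=\ZZ+\Set{t_1,\dots,t_k}$, with the $t_j$ distinct modulo $1$.

It remains to make the $t_j$ rational. Lagarias and Wang \cite{lagarias-wang}
proved a rationality theorem for tilings of the line. The following short
argument, of a kind used in \cite{ggrt}, is enough for us.

Let $f(x)=\sum_{n\in\ZZ}\one_\Omega(x+n)$, a function on $\TT=\RR/\ZZ$ with
nonnegative integer values and integral $1/k$. Call $u\in\TT^k$ {\em good} if
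$\sum_jf(x-u_j)=1$ almost everywhere. The point $t=(t_1,\dots,t_k)$ is good,
and the good points form a closed set, since translation is continuous in
$L^1(\TT)$.

Let $u$ be good, put $\tau=\sum_j\delta_{u_j}$, and let $r$ be a prime not
dividing $k$. Then $f*\tau^{*r}=k^{r-1}\equiv1\pmod r$, and
$\tau^{*r}\equiv\sum_j\delta_{ru_j}\pmod r$ by the multinomial theorem. So the
nonnegative integer $\sum_jf(x-ru_j)$ is at least $1$ almost everywhere. Its
integral is $1$, and therefore $ru$ is good. It follows that $rt$ is good for
every positive integer $r$ coprime to $k$.

Consequently all points of $t+Y$ are good, where $Y$ is the closure of
$\Set{jkt:\ j\ge0}$. This $Y$ is a closed subgroup of $\TT^k$, and its identity
component $Y_0$ is a torus of finite index in $Y$. Choose $m\ge1$ with
$mt\in Y_0$, and then $y\in Y_0$ with $my=mt$. The point $t-y$ is good and
$m(t-y)=0$. Hence $\Omega$ tiles with a set $T'\subseteq\frac1m\ZZ$ of period
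$1$, and $T'$ was constructed from $T$ alone. Now apply Corollary
\ref{cor:cyclic} with $L=\ZZ$ and $M=\frac1m\ZZ$.
\Qed

\noindent{\em Remark.}
Boundedness was used only to make $T$ periodic. So an unbounded set of finite
measure is also spectral if it has a periodic tiling. We do not treat
unbounded tiles which have none.

\medskip
\noindent{\em Proof of Theorem \ref{th:main}.}
We pass to a subgroup of prime index and use induction. Coven and Meyerowitz
\cite{cm} do this when one of the two factors lies in a coset of such a
subgroup, but Szab\'o's examples \cite{szabo} show that this need not happen.
We shall see that one of the factors can always be moved into the subgroup.

The following notation is used in Lemmas \ref{lm:field} and \ref{lm:split}.
The group $G$ is the direct sum of a cyclic group $P$, of order $p^n$ with $p$
prime and $n\ge1$, and of a finite abelian group $H$ whose order is not
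divisible by $p$. We fix a generator $g$ of $P$, write $P'$ for the subgroup
generated by $pg$, and put $K=P'+H$. This is a subgroup of index $p$. For
$E\subseteq G$ let
$$
E_i=\Set{x\in K:\ x+ig\in E},\ \ \ (0\le i<p).
$$
If $\chi$ is a character of $G$ and $\psi$ is its restriction to $K$, then
\begin{equation}\label{classes}
\ft{E}(\chi)=\sum_{i=0}^{p-1}\chi(g)^i\,\ft{E_i}(\psi).
\end{equation}

\begin{lemma}\label{lm:field}
Suppose that $\ft{E}(\chi)=0$.
\begin{itemize}
\item[{\rm (a)}] If $\chi(g)$ has order at least $p^2$, then
$\ft{E_i}(\psi)=0$ for all $i$.
\item[{\rm (b)}] If $\chi(g)$ has order $p$, then $\ft{E_i}(\psi)$ does not
depend on $i$.
\end{itemize}
\end{lemma}

\noindent{\em Proof.}
Let $\zeta=\chi(g)$ have order $p^\alpha$. The numbers $\ft{E_i}(\psi)$ lie in
the field $F$ generated over $\QQ$ by the roots of unity of order
$p^{\alpha-1}\Abs{H}$. As $p$ does not divide $\Abs{H}$, the degree of $\zeta$
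over $F$ is $\varphi(p^\alpha)/\varphi(p^{\alpha-1})$. By \eqref{classes} the
polynomial $\sum_i\ft{E_i}(\psi)z^i$, of degree less than $p$, vanishes at
$\zeta$. In case (a) the degree of $\zeta$ is $p$, so this polynomial is zero.
In case (b) the degree is $p-1$, so the polynomial is a constant multiple of
$1+z+\dots+z^{p-1}$.
\Qed

The next lemma rests on the congruence which is also behind Tijdeman's
dilation theorem \cite{tijdeman,cm}.

\begin{lemma}\label{lm:partition}
Let $H$ be a finite abelian group whose order is not divisible by the prime
$p$, and let $H$ be the disjoint union of $R$ and $C$. If all values of $R*C$
are divisible by $p$, then $R$ or $C$ is empty.
\end{lemma}

\noindent{\em Proof.}
Summing the values of $R*C$ we see that $p$ divides $\Abs{R}\Abs{C}$. Say that
$p$ divides $\Abs{R}$. Then
$$
R*R=R*(1-C)=\Abs{R}-R*C\equiv0\pmod p,
$$
and so the $p$-fold convolution $R^{*p}$ is also $0$ modulo $p$. But
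$R^{*p}\equiv\sum_{x\in R}\delta_{px}\pmod p$, and the points $px$ are distinct
because multiplication by $p$ is injective on $H$. Hence $R$ is empty.
\Qed

We come to the central step. The alternative between rows and columns in its
proof is analogous to the {\em splitting} of \L aba and Londner
\cite{ll-splitting}, who study how a tiling covers the cosets of the subgroup
of order $p$. Here we use the subgroup of index $p$, and Lemma
\ref{lm:partition} shows that the same alternative occurs everywhere.

\begin{lemma}\label{lm:split}
Suppose that $A\oplus B=G$. There is a partition of $H$ into sets
$U_0,\dots,U_{p-1}$, some of which may be empty, such that one of the following
holds:
\begin{itemize}
\item[{\rm (I)}] $A_i*B_j$ is the indicator of $P'+U_j$, for all $i$ and $j$;
\item[{\rm (II)}] $A_i*B_j$ is the indicator of $P'+U_i$, for all $i$ and $j$.
\end{itemize}
Case {\rm (II)} occurs if and only if $\Abs{B_0}=\dots=\Abs{B_{p-1}}$.
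\end{lemma}

\noindent{\em Proof.}
{\em Step 1.} Let $\psi$ be a character of $K$ which is not trivial on $P'$,
and extend it to a character $\chi$ of $G$. Since $\chi(g)^p=\psi(pg)\ne1$, the
order of $\chi(g)$ is at least $p^2$. By \eqref{zeros} and Lemma
\ref{lm:field}(a), either all the $\ft{A_i}(\psi)$ or all the $\ft{B_j}(\psi)$
vanish. Thus the Fourier transform of $A_i*B_j$ is carried by the characters
which are trivial on $P'$, that is, $A_i*B_j$ is invariant under $P'$. We may
therefore write
$$
(A_i*B_j)(x+h)=m_{ij}(h),\ \ \ (x\in P',\ h\in H),
$$
where the functions $m_{ij}$ on $H$ take nonnegative integer values.

\smallskip
{\em Step 2.} Let $\psi$ be any character of $H$, the trivial one included, and
extend it to $K$ by making it trivial on $P'$. Then
$\Abs{P'}\,\ft{m_{ij}}(\psi)=\ft{A_i}(\psi)\ft{B_j}(\psi)$. Extend it further to
a character $\chi\neq1$ of $G$ by putting $\chi(g)=e^{2\pi i/p}$. From
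\eqref{zeros} and Lemma \ref{lm:field}(b) we obtain that
\begin{equation}\label{either}
\mbox{for each $\psi$, the matrix $\bigl(\ft{m_{ij}}(\psi)\bigr)$ is
independent of $i$ or independent of $j$.}
\end{equation}
In both cases the Fourier transform of $m_{ij}-m_{i0}-m_{0j}+m_{00}$ vanishes at
$\psi$. Hence
\begin{equation}\label{additive}
m_{ij}=m_{i0}+m_{0j}-m_{00}.
\end{equation}

\smallskip
{\em Step 3.} Fix $h\in H$. We have
$1=A*B=\sum_{i,j}\delta_{(i+j)g}*A_i*B_j$. Evaluating this at $cg+h$ gives
$\sum_{i+j\equiv c\ ({\rm mod}\ p)}m_{ij}(h)=1$, and adding over $0\le c<p$ gives
$\sum_{i,j}m_{ij}(h)=p$.

By \eqref{additive} we can write $m_{ij}(h)=u_i+v_j$ with integers $u_i,v_j$,
normalized so that $\min_jv_j=0$. Then the $u_i$ are entries of the matrix, so
they too are nonnegative, and
$$
p\sum_iu_i+p\sum_jv_j=p.
$$
So one of these $2p$ numbers is $1$ and the others are $0$. In other words, the
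matrix $(m_{ij}(h))$ consists of one row of ones or one column of ones, and is
zero elsewhere.

Let $R_i$ be the set of $h$ for which we get the $i$-th row, and $C_j$ the set
for which we get the $j$-th column. These $2p$ sets partition $H$ and, as
functions,
$$
m_{ij}=R_i+C_j.
$$

\smallskip
{\em Step 4.} Let $R=\bigcup_iR_i$ and $C=\bigcup_jC_j$. In the following
identities $pR_0$ and $pC_0$ are multiples of indicator functions:
$$
R-pR_0=\sum_i(m_{i0}-m_{00}),\ \ \ \ C-pC_0=\sum_j(m_{0j}-m_{00}).
$$
By \eqref{either}, at each character of $H$ the Fourier transform of one of
these two functions vanishes. Therefore
$$
(R-pR_0)*(C-pC_0)=0,
$$
and it follows that $R*C\equiv0\pmod p$. By Lemma \ref{lm:partition} either $R$
is empty, which gives (I) with $U_j=C_j$, or $C$ is empty, which gives (II) with
$U_i=R_i$.

\smallskip
{\em Step 5.} In case (II) we have $\Abs{A_i}\Abs{B_j}=\Abs{P'}\Abs{U_i}$.
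Choosing $i$ with $U_i$ nonempty, we see that all the $\Abs{B_j}$ are equal. In
case (I) we have $\Abs{A_0}\Abs{B_j}=\Abs{P'}\Abs{U_j}$. The numbers
$\Abs{U_j}$ are not all equal, since $p$ does not divide their sum $\Abs{H}$,
and so neither are the $\Abs{B_j}$.
\Qed

\noindent{\em Conclusion of the proof of Theorem \ref{th:main}.}
We prove the general statement by induction on $\Abs{G_1}$. If $G_1$ is trivial
take $V=\Set{0}$ and $D=B$.

Otherwise let $p$ be a prime dividing $\Abs{G_1}$, let $P$ be the Sylow
$p$-subgroup with its generator $g=g_p$, and let $H$ be the sum of all other
Sylow subgroups of $G$. Then $K$ is the direct sum of $G_0$ and of the cyclic
group $G_1\cap K$, for which we use the generators $pg$ and $g_q$, $q\ne p$. The
digits of $G_1\cap K$ are exactly the digits of $G_1$ other than
$$
I=\Set{0,g,\dots,(p-1)g}.
$$
Thus the induction hypothesis attaches to each tile of $K$ a set $W=V'+D$, where
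$V'$ is a standard set of $G_1$ which does not use $I$. Both $W$ and $I+W$ have
the form required in the theorem. Note that, by Lemma \ref{lm:split}, it depends
only on $B$ which of (I) and (II) occurs.

\smallskip
{\em Case} (I). Let $A$ be any complement of $B$ and put $B'=\sum_jB_j$, a sum
of functions on $K$. For every $i$ we have $A_i*B'=\one_K$. This forces $B'$ to
take only the values $0$ and $1$, so $B'$ is a tile of $K$ and each $A_i$ is a
complement of it. Let $W$ be the set attached to $B'$; it does not depend on
$A$. Then $A_i*W=\one_K$ for all $i$, and
$$
A*W=\sum_i\delta_{ig}*\one_K=1.
$$

{\em Case} (II). Let $A$ be any complement of $B$. For any choice
$z=(z_0,\dots,z_{p-1})$ of elements of $P'$ put $A^z=\sum_i\delta_{z_i}*A_i$.
Since $A_i*B_0$ is the indicator of the $P'$-invariant set $P'+U_i$, we have
$A^z*B_0=\one_K$. As before, $A^z$ is a set, and it is a complement of $B_0$ in
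$K$. Let $W$ be the set attached to $B_0$; it depends on neither $A$ nor $z$.
Then
$$
\sum_i\delta_{z_i}*A_i*W=\one_K\ \ \ \mbox{for all $z$}.
$$
Varying one $z_i$ at a time, we find that each function $F_i=A_i*W$ is invariant
under $P'$, and taking $z=0$ we find that $\sum_iF_i=\one_K$. Because
$\delta_g*I-I=\delta_{pg}-\delta_0$, the function $I*F_i$ is invariant under
translation by $g$. Hence
$$
A*I*W=\sum_i\delta_{ig}*I*F_i=\sum_iI*F_i=I*\one_K=1.
$$

So every complement of $B$ is a complement of $W$ in the first case, and of
$I+W$ in the second. This completes the induction.
\Qed

\noindent{\em Remark.}
Steps 3 and 4 of Lemma \ref{lm:split} use the fact that the $m_{ij}$ take
integer values. Something of this kind is unavoidable: Kiss, Londner, Matolcsi
and Somlai \cite{functional} showed that the Coven--Meyerowitz conditions can
fail when sets are replaced by nonnegative functions. Nor does the conclusion
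that tiles are spectral extend to groups with two generators, as Zhang's example
\cite{zhang} lies in $\ZZ/60\ZZ\times\ZZ/12\ZZ$.

\mysection{A proof that tilings of cyclic groups are quasiperiodic}

\noindent
Lemma \ref{lm:split} also settles an older question.

\begin{dfn} (Quasiperiodic tilings)\\
A tiling $A\oplus B=G$ is {\em quasiperiodic} if one of the factors, say $B$,
can be partitioned into sets $B^{(0)},\dots,B^{(m-1)}$, $m>1$, in such a way
that
$$
A+B^{(k)}=A+B^{(0)}+h_k,\ \ \ (0\le k<m),
$$
where $\Set{h_0,\dots,h_{m-1}}$ is a subgroup of $G$ of order $m$.
\end{dfn}

Haj\'os \cite{hajos} conjectured that every tiling of a nontrivial finite
abelian group is quasiperiodic. Sands \cite{sands} gave a counterexample in a
noncyclic group, and the cyclic case remained open; see \cite{lagarias-szabo}.

\begin{theorem}\label{th:hajos}
If a finite abelian group has a nontrivial cyclic Sylow subgroup, then all its
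tilings are quasiperiodic. In particular Haj\'os's conjecture holds for cyclic
groups.
\end{theorem}

\noindent{\em Proof.}
We keep the notation of Lemma \ref{lm:split} and put $w=p^{n-1}g$, an element of
order $p$. Write each $x\in G$ as $cg+h$ with $0\le c<p^n$ and $h\in H$, and call
$\lfloor c/p^{n-1}\rfloor$ the {\em leading digit} of $x$. For $E\subseteq G$ let
$E^{(k)}$ be the set of elements of $E$ with leading digit $k$.

Let $\chi$ be the character which is trivial on $H$ and has
$\chi(g)=e^{2\pi i/p^n}$. By \eqref{zeros} we may name the factors so that
$\ft{B}(\chi)=0$. We show by induction on $n$ that, whenever $A\oplus B=G$ and
$\ft{B}(\chi)=0$,
\begin{equation}\label{quasi}
A*B^{(k)}=\delta_{kw}*A*B^{(0)},\ \ \ (0\le k<p).
\end{equation}
This gives the theorem, with $h_k=kw$.

If $n=1$ then the $\Abs{B_j}$ are equal, by Lemma \ref{lm:field}(b), and we are
in case (II). So $A*B_k$ does not depend on $k$. As $B^{(k)}=B_k+kg$ and $w=g$,
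we get \eqref{quasi}.

Let $n\ge2$. The group $K$ has the same form as $G$, with $pg$ in place of $g$.
The element $w$ is the same for both groups, and the character corresponding to
$\chi$ is its restriction $\psi$. The leading digit of $x$ in $K$ equals that of
$x+jg$ in $G$, for $0\le j<p$. Writing $B_j^{(k)}$ for the part of $B_j$ with
leading digit $k$ in $K$, it is therefore enough to prove that
\begin{equation}\label{quasi-ij}
A_i*B_j^{(k)}=\delta_{kw}*A_i*B_j^{(0)}\ \ \ \mbox{for all $i,j,k$}.
\end{equation}
By Lemma \ref{lm:field}(a) we have $\ft{B_j}(\psi)=0$ for all $j$.

In case (I) fix $i$ and apply the induction hypothesis to the tiling of $K$ by
$A_i$ and $\sum_jB_j$. This gives the sum over $j$ of the identities
\eqref{quasi-ij}. Since $w\in P'$, both sides of the $j$-th identity are
supported in $P'+U_j$. These sets are disjoint, so each identity holds
separately. In case (II) fix $j$, apply the hypothesis to the tiling of $K$ by
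$\sum_iA_i$ and $B_j$, and separate the terms in the same way by means of the
sets $P'+U_i$.
\Qed

\end{document}
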